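\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\trop}{trop}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\spe}{sp}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\LL}{\mathbb L}
\newcommand{\EE}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}

\title{A tropical gluing formula for motivic curve counts}
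\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjectures of Nicaise, Payne and Schroeter, for every lattice polygon and every genus. The Block--G\"ottsche multiplicity of an individual tropical curve is computed by the $\chi_{-y}$--genera of the relative Hilbert schemes of the algebraic curves that tropicalize to it. For a rational tropical curve, it is the normalized $\chi_{-y}$--genus of their relative compactified Jacobian. We also identify each coefficient of this multiplicity, expanded in $y-2+y^{-1}$, with the degree of a Hodge class on part of a Severi variety.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We prove two formulae for the contribution of a single tropical curve $\Gamma$ to a count of curves in a toric surface.
\begin{equation}\label{f1} y^{-\delta}N_\delta(\Gamma)=\prod_v[m_v]\end{equation}
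\begin{equation}\label{f2}\sum_{d=0}^{\delta} n_d(\Gamma)\,(y-2+y^{-1})^d=\prod_v[m_v]\end{equation}
The right side is the Block--G\"ottsche multiplicity of $\Gamma$, \cite{BG,IM}. The product runs over trivalent vertices, $m_v$ is twice the area of the triangle dual to $v$, and $[m]=(y^{m/2}-y^{-m/2})/(y^{1/2}-y^{-1/2})$. The polynomial $N_\delta(\Gamma)$ is built from Hilbert schemes of points on the curves tropicalizing to $\Gamma$. The number $n_d(\Gamma)$ is the degree of the Hodge class $\lambda_d$ on the part of a $d$--dimensional Severi variety lying over $\Gamma$; see Definition \ref{degree}. Formula (\ref{f1}) settles Conjectures 1.1 and 1.2 of Nicaise, Payne and Schroeter, \cite{NPS}.

Here is the setting. Let $K$ be the field of complex Puiseux series in $t$. Let $\Delta$ be a lattice polygon with $g$ interior and $b$ boundary lattice points, and let $Y$ be its toric surface. Fix $0\le\delta\le g$, put $g_0=g-\delta$, and choose a set $S$ of $g_0+b-1$ points of $(K^*)^2$ with tropicalizations in general position. The curves of degree $\Delta$ through $S$ form a linear system $|L|\cong\mathbb P^\delta$, with universal curve $\cC$. Let $\cT$ be the finite set of irreducible tropical curves of degree $\Delta$ and genus $g_0$ through $\trop S$.

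For $\Gamma\in\cT$, the curves with tropicalization $\Gamma$ form a semialgebraic subset $|L|_\Gamma$ of $|L|(K)$. Given a variety $X$ over $|L|$, let $X_\Gamma\subset X(K)$ be the inverse image of $|L|_\Gamma$, and set
\[\chi_\Gamma(X):=\chi_{-y}(\Vol X_\Gamma)\ ,\]
where $\Vol$ is the motivic volume of Hrushovski and Kazhdan, \cite{HK}.\footnote{Our convention is $\chi_{-y}=\sum_{i,p}(-1)^iy^p\dim \mathrm{Gr}_F^pH^i_c$, so the class $\LL$ of the affine line is sent to $y$.} Nicaise, Payne and Schroeter define $N_r(\Gamma)$ by the expansion\footnote{The shape of this expansion comes from Riemann--Roch and duality on the fibers of the Abel--Jacobi map, as in \cite{PT,GS}. These apply because the curves in $|L|_\Gamma$ are integral, and an end of $\Gamma$ selects a smooth point on each of them.}
\begin{equation}\label{expansion}
(1-q)(1-qy)\sum_{i\ge0}\chi_\Gamma(\Hilb^i(\cC/|L|))\,q^i=\sum_{r=0}^gN_r(\Gamma)\,q^r\bigl((1-q)(1-qy)\bigr)^{g-r}.
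\end{equation}
The last coefficient, $N_g(\Gamma)$, equals $\chi_\Gamma(\bar J)$, where $\bar J$ is the relative compactified Jacobian. For rational $\Gamma$, formula (\ref{f1}) therefore reads
\[\chi_\Gamma(\bar J)=y^g\prod_v[m_v]\ .\]

Formula (\ref{f1}) is proved in \cite{NPS} for $g=1$, and for all $g$ after setting $y=1$. We know of no further cases in the literature, and it is still treated as conjectural in \cite{MR,GHZ}. It was motivated by the conjecture of G\"ottsche and Shende, \cite{GS,BG}, which concerns the sum over all $\Gamma$ in a sufficiently ample linear system. Formula (\ref{f1}) concerns each summand, so it does not follow from an identity between totals. It also requires neither that $Y$ be smooth nor that $\Delta$ be large compared with $\delta$. Other interpretations of Block--G\"ottsche multiplicities are known, using real rational curves, \cite{Mik2}, higher-genus Gromov--Witten invariants, \cite{Bou}, and unrefined stable pairs on threefolds, \cite{MR}.

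Our strategy has a parallel in Parker's tropical gluing formulae, \cite{Par}. There, the contribution of one tropical curve is made into an invariant in its own right, compatible with pushforwards, and is then computed by cutting the curve along its edges. We isolate the contribution of $\Gamma$ in a similar way, but in the $K$--theory of coherent sheaves. The mechanism is that each loop in a degenerate curve makes (\ref{expansion}) vanish to one more order at $q=1$. Away from the curves in $\cT$ there are too many loops, so the leading term at $q=1$ breaks into one piece for each $\Gamma$. We compute that piece in terms of the numbers $n_d(\Gamma)$, and these numbers can be found by gluing. The gluing formula we quote is Bousseau's, \cite{Bou}, which is set in log geometry and whose vertex contribution first appeared in \cite{Par3d}.

Several other ingredients are borrowed. The vanishing caused by loops is a $K$--theoretic version of a vanishing of $\lambda$--classes used in \cite{Bou}. Stratifying by geometric genus follows \cite{PT,KST}, and Lemma \ref{coherent} is an equivariant, degenerate form of the Atiyah-type formulae of \cite{CLMS}. The treatment of contracted components follows \cite{Pan}.

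For an example, let $\Delta$ be the triangle with vertices $(0,0)$, $(2,1)$ and $(1,3)$, and take $\delta=g=2$. Then $S$ has two points, and $\Gamma$ has one vertex, of multiplicity $5$. Formula (\ref{f1}) gives
\[\chi_\Gamma(\bar J)=1+y+y^2+y^3+y^4=5y^2+5y(1-y)^2+(1-y)^4\ .\]
Formula (\ref{f2}) explains the three terms on the right. Over $\Gamma$ there are $5$ rational curves, $\lambda_1$ has degree $5$ on the family of curves of geometric genus $1$, and $\lambda_2$ has degree $1$ on the family of smooth curves.

\subsection{Technical assumptions}\label{assumptions}
General position means that $\trop S$ avoids a finite union of hyperplanes depending only on $\Delta$ and $\delta$. Apart from quoting \cite{Bou}, we use two consequences. The first is from section 4 of \cite{Mik}.

\begin{itemize}
\item[(G1)] A connected parametrized tropical curve of degree $\Delta$ through $\trop S$, with ends of any weight, has first Betti number at least $g_0$. If equality holds, its weighted image is in $\cT$. Each $\Gamma\in\cT$ is an immersed trivalent graph with only transverse double points, $b$ ends of weight one, and $2g_0-2+b$ vertices.
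\end{itemize}

Let $U\subset|L|$ be the open set of integral curves that avoid the torus-fixed points and meet the toric boundary in $b$ distinct points. Let $U_h\subset U$ consist of the curves of geometric genus $h$, and let $V_h\subset U_h$ consist of those that are nodal, and smooth at $S$. The normalization map of a curve in $V_h$ has a normal bundle $\cN$ of degree $2h-2+b$.

\begin{itemize}
\item[(G2)] Each component of $U_h\setminus V_h$ has dimension less than $h-g_0$. At every point of $V_h$ we have $H^1(\cN(-S))=0$, so $V_h$ is smooth of dimension $h-g_0$.
\end{itemize}

To obtain (G2), recall that in the complete linear system, the genus $h$ locus has dimension $b+h-1$, and nodal curves are dense in it.\footnote{For $b\ge4$, density is the classical deformation argument; see \cite{DS}. For $b=3$, it holds because the number of all genus $h$ curves through $b+h-1$ general points, \cite{Mik}, and the number of nodal ones, \cite{Shu}, are given by the same tropical sum.} A dimension count and generic smoothness of the evaluation map give (G2) for $S$ outside a proper subvariety defined over $\CC$. The tropicalization of that subvariety lies in finitely many hyperplanes.

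We need two facts about the ring homomorphism $\Vol$, from the Grothendieck ring of semialgebraic sets over $K$ to $K_0(\Var_\CC)$; see \cite{HK,NPS}. First, let $R$ be the valuation ring of $K$. If $\cX$ is strictly semistable, with open strata $D_J^\circ$ in its special fiber, then
\begin{equation}\label{vol}\Vol\cX(R)=\sum_{J\neq\emptyset}(1-\LL)^{|J|-1}[D^\circ_J]\ .\end{equation}
Second, the source of $\Vol$ is generated by $R$--points of smooth complex varieties and inverse images of rational polyhedra under tropicalization. In particular, it is generated by sets defined over the algebraic closure $F$ of $\CC(t)$ in $K$.

\subsection{Outline of paper}
Section \ref{hodge degrees} defines $n_d(\Gamma)$, and section \ref{first gluing} proves formula (\ref{f2}) as Theorem \ref{thm2}. Section \ref{hilbert} replaces Hilbert schemes by symmetric products of normalized curves. Section \ref{volumes} contains the main step, which finds the leading term at $q=1$ in the volumes of these symmetric products. Formula (\ref{f1}) is then Theorem \ref{thm1}.

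\section{Hodge degrees on a tropical curve}\label{hodge degrees}

This section describes how the Hodge bundle of a family of curves in $|L|$ decomposes, and ends with the definition of $n_d(\Gamma)$.

A \emph{model} of a projective $K$--variety is a flat projective extension over the valuation ring of a discretely valued subfield of $K$ containing $\CC(t)$. We enlarge this subfield whenever convenient, and mark special fibers with the subscript $0$. An \emph{alteration} is a projective, generically finite surjection of integral schemes.

\begin{lemma}\label{tubes}
Let $\Gamma\in\cT$. Any tropical curve supported on $\Gamma$ is an integer multiple of $\Gamma$, and $|L|_\Gamma\subset U$. There is a model $\fB$ of $|L|$ with disjoint open subsets $W_\Gamma\subset\fB_0$, one for each $\Gamma\in\cT$, such that a point of $|L|$ over any real-valued extension field has tropicalization $\Gamma$ exactly when it specializes into $W_\Gamma$.
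\end{lemma}

\begin{proof}
Balancing fixes the ratios of the weights at a trivalent vertex, and equates opposite weights at a double point. The parametrizing graph is connected and its ends have weight one, which gives the first claim. So a curve in $|L|_\Gamma$ is integral. It has Newton polygon $\Delta$, and its $b$ boundary points are distinct because the ends of $\Gamma$ are distinct. Hence it lies in $U$.

Let $\varphi$ be a convex piecewise-linear function on $\Delta$ dual to $\Gamma$. The curve $\sum_m a_mt^{\varphi(m)}x^m=0$ tropicalizes to $\Gamma$ if and only if, after scaling, all the $a_m$ are integral and those at vertices of the dual subdivision are units. This is an open condition on the special fiber of the projective space with coordinates $a_m$. Let $\fB$ be the closure of $|L|$ in the product of these projective spaces over $\Gamma\in\cT$. The resulting open sets are disjoint because every closed point of $\fB_0$ lifts to $|L|(K)$.
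\end{proof}

On any model mapping to $\fB$, we write $W_\Gamma$ again for the inverse image of $W_\Gamma$.

From now on, a stable map is a stable map to $Y$ whose image cycle is in $|L|$. If the image is in $U$, the domain has one main component, birational to the image, and its other components are contracted. Call the map \emph{split} if it factors through the normalization of its image.

\begin{lemma}\label{open}
For each $h'$, the split maps with image in $V_{h'}$ form an open substack of the stack of genus $h$ stable maps.
\end{lemma}

\begin{proof}
It suffices to work over $\CC$, in the complete linear system. The normalization $\tilde C\to Y$ is an immersion, so it extends to a local biholomorphism from a surface containing $\tilde C$ as a smooth divisor. A split map lifts to this surface, and so do all nearby stable maps. The image cycles of these lifts are divisors close to $\tilde C$, so they are smooth curves of genus $h'$. Their images in $Y$ are still nodal.
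\end{proof}

Write $E$ for the Hodge bundle of a family of nodal curves, and $\lambda_k=c_k(E)$. Suppose that the base is integral, and that the geometric generic fiber has dual graph $\Theta$. After an alteration, we can separate the branches at the generic nodes. This gives a family of nodal curves for each vertex $w$ of $\Theta$, and taking residues gives an exact sequence
\begin{equation}\label{residue}0\longrightarrow\bigoplus_wE_w\longrightarrow E\longrightarrow H_1(\Theta)\otimes\cO\longrightarrow0\end{equation}
which is compatible with automorphisms of the family.

\begin{lemma}\label{structure}
Let $Z$ be an irreducible projective $K$--variety carrying a family of genus $h$ stable maps with generic image in $U_{h'}$. Let a finite group $A$ act by automorphisms of these maps. There are normal models $\cZ$ and $\cV$, of alterations of $Z$ and of its image in $|L|$, with a map $p\colon\cZ\to\cV$ over $\fB$, such that the family extends over $\cZ$ and there is an $A$--equivariant exact sequence of vector bundles
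\[0\longrightarrow p^*E'\longrightarrow E\longrightarrow E''\longrightarrow0\ .\]
Here $E'$ is the rank $h'$ Hodge bundle of the normalized image curves, with trivial $A$--action. If the generic image is in $V_{h'}$ and the generic map is not split, then $E''$ surjects equivariantly onto $\cO$. We may choose $\cZ$ to dominate any given model of $Z$.
\end{lemma}

\begin{proof}
The stack of stable maps is proper. So after alterations, both the given family and the family of normalization maps extend over models, and we can arrange that $p$ and (\ref{residue}) exist. The main component gives a summand $E_w$, on which $A$ acts trivially. Over a normal base, a semi-abelian scheme is determined by its generic fiber. Applying this to Jacobians gives $E_w\cong p^*E'$.

If the map is not split, some node of the image has connected inverse image. Either branch of this node then determines an oriented edge of $\Theta$ that lies on a cycle. This oriented edge is fixed by $A$, because $A$ fixes the main component pointwise. Its residue is the required surjection.
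\end{proof}

\begin{defn}\label{degree}
Let $Z$ be an irreducible $(h-g_0)$--dimensional family of genus $h$ stable maps over $K$. Choose a model $\cZ\to\fB$, of an alteration of degree $a$ of a compactification of $Z$, over which the family extends. Write $[\cZ_0]=\sum_Tm_T[T]$ as a sum over irreducible components, and define
\[\deg_\Gamma Z:=\frac1a\sum_{T\cap W_\Gamma\neq\emptyset}m_T\int_T\lambda_{h-g_0}\ .\]
Define $n_d(\Gamma)$ to be the sum of $\deg_\Gamma V$ over the components $V$ of $V_{g_0+d}$, each equipped with its family of normalization maps.
\end{defn}

Any two choices of $\cZ$ are dominated by a third, so the projection formula shows that $\deg_\Gamma Z$ is independent of choices.

\section{Gluing formula for Hodge degrees}\label{first gluing}

We now compute $n_d(\Gamma)$ by comparing it with the contribution of $\Gamma$ to Gromov--Witten invariants.

As in \cite{Bou}, choose a polyhedral decomposition of $\mathbb R^2$, asymptotic to the fan of $Y$, that has $\trop S$ among its vertices and every curve of $\cT$ in its $1$--skeleton. It defines a toric degeneration of $Y$, in which $S$ extends to a set of sections. Let $\cM_h$ be the stack of genus $h$, degree $\Delta$ stable log maps to this degeneration, with $b$ unordered contact points of order one, and one marked point sent to each section. It is proper over the base. Its fibers have virtual classes of dimension $k=h-g_0$, which correspond under the specialization map $\spe$.

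Let $\cM^\circ$ be the open substack of the special fiber on which the dual graph has first Betti number at most $g_0$. The tropicalizations of a log map in $\cM^\circ$ form a connected family, whose closure contains the tropicalizations of any generization. By (G1), they all have the same image, which is in $\cT$. So $\cM^\circ$ is a disjoint union of open substacks $\cM^\circ_\Gamma$.

By (\ref{residue}), $\lambda_k$ vanishes on every cycle in the complement of $\cM^\circ$. Integration of $\lambda_k$ therefore factors through $A_k(\cM^\circ)=\bigoplus_\Gamma A_k(\cM^\circ_\Gamma)$. Write $\int_\Gamma$ for its component at $\Gamma$.

The decomposition formula of \cite{ACGS} writes the virtual class of the special fiber as a sum over rigid tropical curves. A term meets $\cM^\circ_\Gamma$ only if its rigid curve has image $\Gamma$, so $\int_\Gamma$ collects exactly the terms with that image. Bousseau evaluates these terms by gluing contributions of vertices. The result is the following statement, whose sum over $\cT$ is Theorem 1 of \cite{Bou}, and which is how that theorem is proved.

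\begin{thm}[Bousseau]\label{bousseau} For each $\Gamma\in\cT$,
\[\sum_{h\ge g_0}(-1)^{h-g_0}u^{2h-2+b}\int_\Gamma[(\cM_h)_0]^{\vir}=\prod_v2\sin(m_vu/2)\ .\]
\end{thm}

For an irreducible $k$--dimensional closed substack $Z$ of the generic fiber, we have
\begin{equation}\label{compatible}\int_\Gamma\spe[Z]=\deg_\Gamma Z\ .\end{equation}
Indeed, on a normal model mapping to $\cM_h$, a component $T$ contributes to either side only if its generic point lands in some $\cM^\circ_{\Gamma'}$. In that case, the tropicalization of the generic image curve, taken with the valuation of $T$, is supported on $\Gamma'$. By Lemma \ref{tubes} it equals $\Gamma'$, so $T$ meets $W_{\Gamma'}$ and none of the other sets $W_\Gamma$.

\begin{thm}\label{thm2} For each $\Gamma\in\cT$,
\[\sum_dn_d(\Gamma)(y-2+y^{-1})^d=\prod_v[m_v]\ .\]
\end{thm}

\begin{proof}
Represent the virtual class of the generic fiber by a cycle, and let $Z$ be a component of this cycle. If the generic image curve of $Z$ is not in $U$, then $\deg_\Gamma Z=0$ by Lemma \ref{tubes}. Otherwise this curve is in some $U_{h'}$, and the image of $Z$ in $|L|$ has dimension $e\le h'-g_0$. In the notation of Lemma \ref{structure},
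\[\lambda_k=\sum_ap^*c_a(E')\,c_{k-a}(E'')\ .\]
A term can be nonzero on $\cZ_0$ only if $a\le e$ and $k-a\le h-h'$. These inequalities force $a=e=h'-g_0$. By (G2), $Z$ then dominates a component $V$ of $V_{h'}$. The remaining factor is the top Chern class of $E''$, which vanishes unless the generic map is split.

The pushforward $p_*(c_{h-h'}(E'')\cap[\cZ_0])$ is $[\cV_0]$ times the degree of $c_{h-h'}(E'')$ on the generic fiber of $p$. This is an equality of top-dimensional cycles, so it still holds after we keep only the components meeting $W_\Gamma$.

Let $\cM(V)$ be the substack of the generic fiber consisting of split maps with image in $V$. It is open by Lemma \ref{open}, so our cycle restricts to its virtual class. Summing over $Z$ and using (\ref{compatible}) gives
\begin{equation}\label{sumV}
(-1)^{k}\int_\Gamma[(\cM_h)_0]^{\vir}=\sum_{h'\le h}\ \sum_{V\subset V_{h'}}(-1)^{h'-g_0}c_h(V)\deg_\Gamma V\ ,\end{equation}
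where $c_h(V)$ is the virtual integral of the Euler class of $(E'')^\vee$ over a general fiber of $\cM(V)\to V$.

We compute $c_h(V)$ following \cite{Pan}. First drop the point conditions. The nodal curves of genus $h'$ form a smooth variety with tangent spaces $H^0(\tilde C,\cN)$. Give each normalization $\tilde C$ the log structure of its $b$ boundary points. The stack of degree one log maps $f$ to these curves $\tilde C$ maps to the stack of split log maps, bijectively on points and automorphism groups. The two deformation complexes differ by the cone of
\[H^0(\tilde C,\cN)\longrightarrow R\Gamma(f^*\cN)\ .\]
Since $f_*\cO=\cO$, this cone is $H^1(f^*\cN)[-1]$, of rank $h-h'$. So our map of stacks is an isomorphism on tangent spaces and is injective on obstruction spaces. It is therefore an isomorphism, and the virtual classes differ by the Euler class of $H^1(f^*\cN)$.

Now restore the point conditions. By (G2), their normal components cut out $V$ transversely. Their tangential components are point conditions on $\tilde C$, which the divisor equation removes. Thus $\cM(V)\to V$ is proper, and $c_h(V)$ is the integral of the Euler class of
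\[H^1(f^*\cN)\oplus H^1(f^*\cO)/H^1(\tilde C,\cO)\]
over the virtual class of genus $h$, degree one log maps to $\tilde C$. By \cite{AMW}, we may use relative stable maps instead. The integral is then a degree one invariant of the local curve $\cN\oplus\cO$. In degree one, the relative points have no effect, and the answer from \cite{Pan,BP} is
\[\sum_{h\ge h'}c_h(V)u^{2(h-h')}=\Bigl(\frac{\sin(u/2)}{u/2}\Bigr)^{\deg\cN}.\]

As $\deg\cN=2h'-2+b$, equation (\ref{sumV}) and Theorem \ref{bousseau} give
\[\sum_d(-1)^dn_d(\Gamma)\,(2\sin(u/2))^{2d+2g_0-2+b}=\prod_v2\sin(m_vu/2)\ .\]
There are $2g_0-2+b$ vertices. Divide by this power of $2\sin(u/2)$ and set $y=e^{iu}$, so that $-4\sin^2(u/2)=y-2+y^{-1}$.
\end{proof}

\section{Hilbert schemes and symmetric products}\label{hilbert}

Here we show that singularities only multiply the generating series of Hilbert schemes by a polynomial. The argument is a version in families of the rationality argument of \cite{BRV}. For a variety $X$ over $V$, write
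\[\zeta_X(q):=\sum_i[\Sym^i(X/V)]q^i\in K_0(\Var/V)[[q]]\ .\]

\begin{lemma}\label{factor}
We can partition $U$ into finitely many smooth irreducible varieties $V$, each contained in some $V_h$ or $U_h\setminus V_h$, with the following properties. The normalizations of the curves over $V$ form a smooth family $\tilde\cC$, and
\[\sum_i[\Hilb^i(\cC/V)]q^i=P_V(q)\,\zeta_{\tilde\cC}(q)\]
for a polynomial $P_V\in K_0(\Var/V)[q]$. If $V\subset V_h$, the geometric fibers of $P_V$ are $(1-q+\LL q^2)^{g-h}$.
\end{lemma}

\begin{proof}
By Noetherian induction, we may shrink $V$ finitely many times. So assume that $\tilde\cC$ exists, and that the reduced inverse image $\Sigma\subset\tilde\cC$ of the singular points is finite \'etale over $V$. Let $H(q)$ be the generating series of subschemes supported at the singular points. Splitting subschemes according to their support gives the stated equation with $P_V=H/\zeta_\Sigma$. We must show that this series is a polynomial.

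For any finite \'etale $\Sigma'$, the series $1/\zeta_{\Sigma'}$ is a polynomial. To see this, lift it to the Burnside ring of the monodromy group. Counting points fixed by a subgroup sends it to $\prod_o(1-q^{|o|})$, where $o$ runs over the orbits of that subgroup. These counts determine elements of the Burnside ring.

Fix $c$ so that all functions vanishing to order $c$ along $\Sigma$ descend to the singular curves. An ideal counted by $H$ generates $\cO_{\tilde C}(-D)$ for some divisor $D$ supported on $\Sigma$, and then contains $\cO_{\tilde C}(-D-c\Sigma)$. So the ideals with given $D$ contribute a polynomial $H_D(q)$. Write $D=D_0+D_1$, where $D_0=\min(D,c\Sigma)$. Then $D_1$ is an arbitrary effective divisor on the subset $\Sigma_1$ where $D_0$ has multiplicity $c$.

After shrinking $V$ once more, choose functions $\pi_x$, depending algebraically on $x\in\Sigma$, such that $\pi_x$ has a simple zero at $x$ and $\pi_x-1$ vanishes to order $c$ at the other points of $\Sigma$. Put $\phi=\prod_x\pi_x^{D_1(x)}$. For $f\in\cO_{\tilde C}(-D_0)$, the function $(\phi-1)f$ vanishes to order $c$ along all of $\Sigma$. So $f$ descends if and only if $\phi f$ does. Multiplication by $\phi$ therefore identifies the ideals for $D_0$ with those for $D$, and raises colength by $\deg D_1$.

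The divisors $D_0$ form a finite \'etale scheme over $V$. By the above, $P_V$ is the pushforward from this scheme of
\[H_{D_0}\,\zeta_{\Sigma_1}/\zeta_\Sigma=H_{D_0}/\zeta_{\Sigma\setminus\Sigma_1}\ ,\]
which is a polynomial. Finally, the subschemes of length $i\ge1$ supported at a node form a chain of $i-1$ lines. So each node contributes $(1-q+\LL q^2)/(1-q)^2$ to $H$.
\end{proof}

\section{Volumes of symmetric products}\label{volumes}

In this section, assume that $S$ is defined over $F=\overline{\CC(t)}$, and work with varieties over $F$. Fix $\Gamma\in\cT$, a stratum $V$ from Lemma \ref{factor} whose curves have geometric genus $h$, and a variety $X\to V$. Our goal, reached in Proposition \ref{leading}, is the behavior at $q=1$ of
\[Q_X(q):=(1-q)(1-qy)\sum_i\chi_\Gamma\bigl(X\times_V\Sym^i(\tilde\cC/V)\bigr)q^i\ .\]
This series is additive in $X$. So we may assume that $X$ is smooth and irreducible, and may shrink it.

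\subsection{A coherent formula}
Spread everything out over a smooth projective complex curve $B$, on which our valuation is given by a point $0$ with local parameter $s$. After shrinking $X$ and passing to a cover of $B$, there is a projective toroidal pair $(\cX,D)$, with an action of a finite group $G$ and an invariant map to $\fB$, such that:
\begin{itemize}
\item $G$ acts freely on $\cX\setminus D$, with quotient $X$;
\item the normalization maps extend to a $G$--equivariant family of stable maps $\cC'$ over $\cX$;
\item $\cX_0\subset D$ is reduced, $\cX\to B$ is log smooth along it, and $\cX_0\setminus W_\Gamma$ is a union of strata.
\end{itemize}
To construct it, take a Galois cover of $X$ that lifts to a finite cover of the stack of stable maps by a projective scheme. Take an equivariant log resolution of a compactification mapping to that scheme and to $\fB$. The action extends to the family because the stack is separated and the base is normal. Then normalize after a base change whose ramification at $0$ is divisible by all multiplicities in the special fiber. These properties persist under further base change, which leaves $\cX_0$ unchanged. Away from $0\in B$, we shrink and resolve as needed.

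Let $D'$ be the closure of $D\setminus\cX_0$, and let $\Omega$ be the bundle of log $1$--forms of $\cX$ relative to $B$, near $\cX_0$. Writing $I_Z$ for the ideal sheaf of a reduced subscheme $Z$, define
\[\mathcal I:=I_{D'\cup(\cX_0\setminus W_\Gamma)}/I_D\ ,\qquad \EE(q):=\Lambda_{-q}E^\vee\otimes\Lambda_{-qy}E\ .\]
Here $\Lambda_x=\sum_p x^p\Lambda^p$, and $\mathcal I$ is a sheaf on $\cX_0$. Let $\chi^G$ denote the Euler characteristic of $G$--invariant cohomology.

\begin{lemma}\label{coherent}
$Q_X(q)=\chi^G\bigl(\cX_0,\ \mathcal I\otimes\Lambda_{-y}\Omega\otimes\EE(q)\bigr)$.
\end{lemma}

\begin{proof}
We use the following form of Hodge theory. Let $(P,\partial)$ be a projective toroidal pair, $\iota$ the inclusion of $P\setminus\partial$, and $Z_1\subset Z_2$ closed unions of strata. Then
\begin{equation}\label{hodge}
\chi_{-y}H_c^*(Z_2\setminus Z_1,R\iota_*\QQ)=\chi\bigl(I_{Z_1}/I_{Z_2}\otimes\Lambda_{-y}\Omega^1_P(\log\partial)\bigr)\ ,\end{equation}
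equivariantly for any finite group preserving these data. By additivity, it is enough to treat $Z_2=P$. When $\partial$ has simple normal crossings and $Z_1$ is a divisor, (\ref{hodge}) is the usual description of the Hodge filtration on relative cohomology by the complex $\Omega^\bullet(\log\partial)(-Z_1)$. The general case follows from an equivariant toroidal resolution $\pi$, because log forms pull back to log forms, and $R\pi_*I_{\pi^{-1}Z_1}=I_{Z_1}$.\footnote{Work in a toric chart, and resolve $\cO_{\pi^{-1}Z_1}$ by structure sheaves of closed strata. Each pushes forward to the structure sheaf of its image. In each weight, the resulting complex computes the cohomology of a union of open faces of a cone, and this union is empty or star-shaped.}

Let $j$ be the inclusion of $\fB\setminus\fB_0$. For any variety $f\colon M\to|L|$, use mixed Hodge modules, \cite{Sai}, to define
\[\theta(M):=\chi_{-y}H^*_c(W_\Gamma,Rj_*Rf_!\QQ)\ .\]
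This is additive in $M$. If $M$ has a projective, strictly semistable model mapping to $\fB$, then proper base change and (\ref{vol}) give
\[\theta(M)=\sum_{J\ne\emptyset}(1-y)^{|J|}\chi_{-y}(D_J^\circ\cap W_\Gamma)=(1-y)\chi_\Gamma(M)\ .\]
By resolution of singularities and semistable reduction, $\theta(M)=(1-y)\chi_\Gamma(M)$ holds for any given $M$ once $B$ is replaced by a sufficiently large cover.

Take $M=X\times_V\Sym^i(\tilde\cC/V)$. Let $P$ be the $i$th fiber power of $\cC'$ over $\cX$, with boundary the inverse image of $D$. A family of nodal curves is log smooth and saturated, so $P$ is toroidal. The variety $M$ is the quotient of its interior by $G\times\mathfrak S_i$. We can therefore compute $\theta(M)$ on $P$ and take invariants.

Points over $D'$ contribute nothing. Indeed, in a toric chart around such a point, the complement of the special fiber retracts onto an orbit, as does its intersection with the boundary, so their relative cohomology vanishes. It remains to apply (\ref{hodge}) to the inverse images of $D'\cup(\cX_0\setminus W_\Gamma)$ and $D$. Their ideals are pulled back from $\cX$, because $P\to\cX$ is flat with reduced fibers.

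Along the special fiber, the log cotangent bundle of $P$ has a filtration whose pieces are the line spanned by $ds/s$, the pullback of $\Omega$, and the sum of the relative dualizing sheaves of the $i$ factors. The first piece cancels the factor $1-y$ in $\theta$. The relative Hodge cohomology of one factor is $\cO-E^\vee-yE+y\cO$. By the K\"unneth formula, taking $\mathfrak S_i$--invariants gives its $i$th graded symmetric power. The generating series of these powers is $\EE(q)/((1-q)(1-qy))$.
\end{proof}

\subsection{The contribution of $\Gamma$ to a coherent class}
By (\ref{residue}), each invariant loop in a dual graph gives a factor $1-q$ of $\EE(q)$. Stabilizers in $G$ may permute loops, so we need to count the invariant ones.

\begin{lemma}\label{loops}
Let $z\in\cX_0$ be a closed point fixed by a subgroup $A\subset G$, and let $\Theta$ be the dual graph of $\cC'_z$. Then $\dim H_1(\Theta,\QQ)^A\ge g_0$. The inequality is strict unless $z\in W_{\Gamma'}$ for some $\Gamma'\in\cT$.
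\end{lemma}

\begin{proof}
First we find an $A$--invariant valuation centered at $z$. The completed local ring has the form $\CC[[\Pi]][[x_1,\dots,x_r]]$, where $\Pi$ is the characteristic monoid. Choose an $A$--invariant homomorphism $w\colon\Pi\to\mathbb N$ that is positive away from $0$. Take the monomial valuation with weights $w$ on $\Pi$ and $1$ on each $x_i$. Its valuation ideals are $\sum_{w(\pi)+k\ge c}\pi\mathfrak m_z^k$, so it is $A$--invariant. Rescale it to extend our valuation on $\CC(B)$, and let $F_z$ be the completed fraction field.

The generic curve $C$ over $F_z$ has a semistable model with dual graph $\Theta$. Let $\Theta'$ be the minimal skeleton of $C_{\bar F_z}$ punctured at its $b\geq3$ boundary points. Then $H_1(\Theta')=H_1(\Theta)$, and $\Theta'\to\mathbb R^2$ is a balanced parametrization of the tropicalization of $C$; see \cite{BPR}.

The automorphisms of $\bar F_z$ that lift elements of $A$ preserve the valuation. They act on $\Theta'$ through a finite group, inducing the given action on $H_1(\Theta)$. The map to $\mathbb R^2$ is invariant because the map to $Y$ is. Take the quotient of $\Theta'$, and give each edge the sum of the weights of the edges above it. This is a connected, balanced, parametrized tropical curve with the same weighted image. Its first Betti number is $\dim H_1(\Theta,\QQ)^A$. The result now follows from (G1) and Lemma \ref{tubes}.
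\end{proof}

Write $K^G(T)$ for the Grothendieck group of $G$--equivariant coherent sheaves on $T$, tensored with $\QQ$. For $T$ projective over $\CC$ or $F$, it has the following generators. For each irreducible subvariety $Z$, let $A$ be its pointwise stabilizer, and choose any alteration $\pi\colon Z'\to Z$, with trivial $A$--action. Then $K^G(T)$ is spanned by the classes
\begin{equation}\label{generators}[Z',\rho]:=\Ind_A^G(R\pi_*\cO_{Z'}\otimes\rho)\ ,\end{equation}
where $\rho$ is a representation of $A$. This follows by induction on supports. Modulo smaller supports, a sheaf on the orbit of $Z$ is a semilinear representation, over the function field of $Z$, of the setwise stabilizer $G_Z$. By Hilbert's Theorem 90, restricting it to $A$ and inducing back multiplies it by $[G_Z:A]$.

\begin{lemma}\label{divisible}
For $\alpha\in K^G(\cX_0)$, the polynomial $\chi^G(\alpha\otimes\EE(q))$ is divisible by $(1-q)^{g_0}$. If $\alpha$ is supported on the complement of $\bigcup_{\Gamma'\in\cT}W_{\Gamma'}$, it is divisible by $(1-q)^{g_0+1}$.
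\end{lemma}

\begin{proof}
Use generators $[Z',\rho]$ for which (\ref{residue}) exists on $Z'$. Our polynomial is then $\chi(Z',(\rho\otimes\EE(q))^A)$. The bundle $E$ has an equivariantly trivial quotient of rank $r=\dim H_1(\Theta,\QQ)^A$, so $\EE(q)$ is divisible by $(1-q)^r$. Apply Lemma \ref{loops} at a general point of $Z$.
\end{proof}

Define
\[\ell(\alpha):=\frac{\chi^G(\alpha\otimes\EE(q))}{(1-q)^{g_0}}\bigg\rvert_{q=1}.\]
By Lemma \ref{divisible} and the localization sequence, $\ell$ factors through the surjection
\[K^G(\cX_0)\longrightarrow\bigoplus_{\Gamma'\in\cT}K^G(W_{\Gamma'})\ .\]
Write $\ell_\Gamma$ for its component at $\Gamma$. This functional plays the role that tropical completion plays in \cite{Par}.

The sheaf $\mathcal I$ vanishes on $W_{\Gamma'}$ for $\Gamma'\ne\Gamma$. Since $\cX_0$ is reduced, it equals $I_{D'}/sI_{D'}$ on $W_\Gamma$. Let $\spe\colon K^G(\cX_F)\to K^G(\cX_0)$ be specialization from the geometric generic fiber. Lemma \ref{coherent} now gives
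\begin{equation}\label{specialized}
\frac{Q_X(q)}{(1-q)^{g_0}}\bigg\rvert_{q=1}=\ell_\Gamma\bigl(\spe(I_{D'}\otimes\Lambda_{-y}\Omega)\bigr)\ .\end{equation}
So we can work on the generic fiber, where (G2) is available.

For $\alpha\in K^G(\cX_F)$, let $r(\alpha)$ be the generic rank of the $G$--invariant part of its derived pushforward to the closure of $V$. If $\dim V<h-g_0$, set $\deg_\Gamma V=0$.

\begin{lemma}\label{rank}
For all $\alpha\in K^G(\cX_F)$,
\[\ell_\Gamma(\spe\alpha)=(1-y)^h\,r(\alpha)\deg_\Gamma V\ .\]
\end{lemma}

\begin{proof}
Take $\alpha=[Z',\rho]$, and let $\cZ\to\cX$ be a model of $Z'$. Let $\beta$ be the structure sheaf of the scheme-theoretic closure of $W_\Gamma$ in $\cZ_0$. Specialization commutes with proper pushforward, so $\ell_\Gamma(\spe\alpha)$ is the coefficient of $(1-q)^{g_0}$ in
\begin{equation}\label{onZ}\chi\bigl(\cZ_0,\ \beta\otimes(\rho\otimes\EE(q))^A\bigr)\ .\end{equation}

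If the generic image curve of $Z$ is not in $U$, then $\beta=0$ and $r(\alpha)=0$. So assume that this curve is in $U_{h'}$, and choose $Z'$ and $p\colon\cZ\to\cV$ using Lemma \ref{structure}. Let $e=\dim\cV_0\le h'-g_0$. If $E'$ has Chern roots $x_i$, then
\begin{equation}\label{ch}
\mathrm{ch}\,\Lambda_{-q}(E')^\vee=\prod_i\bigl((1-q)+q(1-\exp(-x_i))\bigr)=\sum_a(1-q)^{h'-a}q^a\bigl(c_a(E')+\dotsb\bigr),\end{equation}
where the omitted terms have degree greater than $a$. Push forward to $\cV_0$ and apply Riemann--Roch. Only terms with $a\le e$ survive, so (\ref{onZ}) is divisible by $(1-q)^{h'-e}$. There are now three cases.

Suppose that $e<h'-g_0$. Then $\ell_\Gamma(\spe\alpha)=0$. Either $Z$ does not dominate $V$, or $\dim V<h-g_0$, so the right side also vanishes.

Suppose that $e=h'-g_0$ and $h'<h$. Then $r(\alpha)=0$, and the generic image curve is in $V_{h'}$ by (G2). Maps with image of genus $h$ are dense in $\cX_F$, so Lemma \ref{open} shows that the generic map over $Z$ is not split. Hence $E''$ has an equivariantly trivial quotient. This supplies one more factor of $1-q$, and $\ell_\Gamma(\spe\alpha)=0$.

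In the remaining case, $h'=h$ and $e=h-g_0$. So $Z$ dominates $V$, and $E=p^*E'$ with trivial $A$--action. Let $c$ be the generic rank of $Rp_*\cO_{\cZ}$. The top-dimensional cycle of $Rp_*\cO_{\cZ_0}$ is $c[\cV_0]$, so that of $Rp_*\beta$ is the part of $c[\cV_0]$ meeting $W_\Gamma$. By (\ref{ch}), the required coefficient is
\[\dim\rho^A\cdot c\,(1-y)^h\sum_{T\cap W_\Gamma\ne\emptyset}m_T\int_Tc_e(E')\ ,\]
where $T$ runs over components of $\cV_0$. If the alteration of $V$ has degree $a$, the sum is $a\deg_\Gamma V$, and $r(\alpha)=ac\dim\rho^A$.
\end{proof}

\begin{prop}\label{leading}
The series $Q_X(q)$ is a polynomial divisible by $(1-q)^{g_0}$. If $X_v$ is a general fiber of $X\to V$, then
\[\frac{Q_X(q)}{(1-q)^{g_0}}\bigg\rvert_{q=1}=(1-y)^{2h-g_0}\,\chi_{-y}(X_v)\deg_\Gamma V\ .\]
\end{prop}

\begin{proof}
The first claim follows from Lemmas \ref{coherent} and \ref{divisible}. Over a dense open subset of $V$, the pair $(\cX_F,D')$ is log smooth, and $\Omega$ is an extension of the fiberwise log forms by a trivial bundle of rank $\dim V$. Applying (\ref{hodge}) to a general fiber gives
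\[r(I_{D'}\otimes\Lambda_{-y}\Omega)=(1-y)^{\dim V}\chi_{-y}(X_v)\ .\]
Combine this with (\ref{specialized}) and Lemma \ref{rank}, recalling that $\deg_\Gamma V=0$ unless $\dim V=h-g_0$.
\end{proof}

\section{Gluing formula for Hilbert schemes}

We can now identify the left sides of (\ref{f1}) and (\ref{f2}).

\begin{thm}\label{thm1}
Let $\Delta$ be any lattice polygon, let $0\le\delta\le g$, and let $\trop S$ be in general position. For every $\Gamma\in\cT$, we have $N_r(\Gamma)=0$ for $r>\delta$, and
\[N_\delta(\Gamma)=y^\delta\prod_v[m_v]\ .\]
In particular, if $\delta=g$, then $\chi_\Gamma(\bar J)=y^g\prod_v[m_v]$.
\end{thm}

\begin{proof}
First suppose that $S$ is defined over $F$. Since $|L|_\Gamma\subset U$, we can compute the left side of (\ref{expansion}) using the strata of Lemma \ref{factor}. Apply Proposition \ref{leading} to each coefficient of each polynomial $P_V$. This shows that (\ref{expansion}) is divisible by $(1-q)^{g_0}$. The terms on its right side vanish at $q=1$ to the distinct orders $g-r$, so $N_r(\Gamma)=0$ for $r>\delta$.

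Now compare coefficients of $(1-q)^{g_0}$. By (G2), the only strata that contribute are dense in components of the varieties $V_h$. For these, a fiber of $P_V(1)$ has $\chi_{-y}$--genus $y^{g-h}$. Writing $h=g_0+d$, we obtain
\[(1-y)^{g_0}N_\delta(\Gamma)=\sum_d(1-y)^{g_0+2d}\,y^{\delta-d}\,n_d(\Gamma)\ .\]
Equivalently,
\[y^{-\delta}N_\delta(\Gamma)=\sum_dn_d(\Gamma)(y-2+y^{-1})^d\ ,\]
and Theorem \ref{thm2} gives the result.

It remains to allow arbitrary Puiseux series as coordinates of $S$. The coefficients $N_r(\Gamma)$ are determined by the classes of the sets $\Hilb^i(\cC/|L|)_\Gamma$ with $i\le g$. By section \ref{assumptions}, each such class is a difference $[A_i]-[A_i']$ of classes of sets defined over $F$. So there are semialgebraic sets $A_i''$ and semialgebraic bijections
\[\Hilb^i(\cC/|L|)_\Gamma\sqcup A_i'\sqcup A_i''\longrightarrow A_i\sqcup A_i''\ .\]
Regard the coordinates of $S$, and the finitely many coefficients defining the sets $A_i''$ and these maps, as unknowns. The requirement that the maps are bijections and that $\trop S$ has its given value is a first-order condition over $F$, and it has a solution in $K$. The theory of algebraically closed, nontrivially valued fields is model complete, so it has a solution in $F$. This gives a configuration defined over $F$ with the same tropicalization and the same $N_r(\Gamma)$, to which the first part of the proof applies.
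\end{proof}

\end{document}
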